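\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}

\title{Anosov flows on finite covers of mixed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed irreducible 3-manifold whose JSJ decomposition is nontrivial and has a hyperbolic piece is finitely covered by a manifold with a transitive Anosov flow. Nothing further is assumed about the pieces or the gluing maps. The flow is skew $\R$-covered, and hence orbit equivalent to a Reeb flow. It is assembled from bicontact plugs on covers of the pieces. The main steps are a virtual fibering theorem that controls both the Euler class and the boundary values of the fibration, and a convexity argument that turns approximate matching of boundary data into exact matching.
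\end{abstract}

\maketitle

\section{Introduction}

A basic problem about Anosov flows is to decide which closed 3-manifolds carry them. Beyond geodesic flows and suspensions, examples come from surgery and gluing, starting with Franks--Williams \cite{FW}, Handel--Thurston \cite{HT} and Goodman \cite{Go}. B\'eguin, Bonatti and Yu \cite{BBY} proved a general gluing theorem for blocks with transverse boundary, and Paulet \cite{Pa} did so for quasi-transverse boundary. In these constructions the dynamics restricts both the pieces and the gluing maps.

Since the virtual fibering theorem \cite{Ag08,Ag13,Wi,PW}, it is natural to ask the question up to finite covers; see \cite{Po} for a survey of existence problems. Two recent papers connect Anosov flows with fibrations. B\'eguin, Bonatti, Ma and Yu \cite{BBMY} construct them on many fibered hyperbolic manifolds. Pinsky and Salmoiraghi \cite{PS} use Hozoori's contact criterion \cite{Ho} to build plugs on certain bundles with punctured fiber, and glue them into toroidal manifolds, for instance particular unions of two figure-eight knot complements.

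In this paper we start from the manifold. A closed oriented irreducible 3-manifold is \textbf{mixed} if it has at least one JSJ torus and at least one hyperbolic JSJ piece.

\begin{theorem}[Virtual existence]\label{thm:main}
Every mixed 3-manifold has a finite cover carrying a skew $\R$-covered Anosov flow. In particular this cover carries a transitive Anosov flow, and an Anosov Reeb flow.
\end{theorem}

\begin{corollary}
Glue the exterior of any hyperbolic knot in $S^3$ to the exterior of any nontrivial knot, by any homeomorphism of the boundaries. The resulting manifold has a finite cover with an Anosov Reeb flow.
\end{corollary}

We do not treat closed hyperbolic manifolds or graph manifolds, and we obtain no bound on the degree of the cover.

Call a fibration over the circle \textbf{framed} if the plane field tangent to the fibers has zero rational Euler class. The plug construction of \cite{PS} extends to framed fibrations with boundary. Agol's theorem gives no control on the Euler class, and a nonzero rational class survives in every cover. So we must find new fibrations, and find them compatibly on all pieces.

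\begin{theorem}[Framed fibering]\label{thm:framed}
Every mixed 3-manifold has a finite cover with a rational cohomology class that restricts to the class of a framed fibration on each hyperbolic piece.
\end{theorem}

Sections~\ref{s:back}--\ref{s:plugs} construct plugs and show that they glue in a finite cover as soon as their boundary classes have the same distribution on the two sides of each torus. Section~\ref{s:fib} produces framed fibrations of a cusped manifold with approximately prescribed boundary classes. It follows Agol's induction on guts \cite{Ag08}, in the sutured form of Friedl and Kitayama \cite{FK}, but perturbs by classes with compact support in an infinite cyclic cover. Section~\ref{s:match} passes from approximate to exact matching, and Section~\ref{s:proof} proves the two theorems.

Several ideas are borrowed. Rotating one contact structure along the Reeb flow of the other is taken from \cite{PS}; compare the padding of \cite{BST}. Building a cover by solving gluing equations for a measure is as in \cite{Ag13}. Averaging Euler classes over the sheets of a cyclic cover was used by Liu \cite{Liu}.

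\section{Anosov flows and rotating bicontact structures}\label{s:back}

All manifolds are oriented. Cohomology has real coefficients unless indicated. A \textbf{cusped manifold} is a compact connected 3-manifold with nonempty boundary and finite volume hyperbolic interior. Its boundary tori are its \textbf{cusps}.

\begin{theorem}[Hozoori \cite{Ho}]\label{thm:Ho}
On a closed 3-manifold, let $\alpha$ be a negative contact form whose Reeb field lies in a positive contact structure $\xi_+$. Then a vector field spanning $\ker\alpha\cap\xi_+$ is Anosov.
\end{theorem}

\begin{definition}
A \textbf{rotating pair} $(\alpha,\Omega)$ consists of a negative contact form $\alpha$ and a complex 1-form $\Omega$ that vanishes on its Reeb field, such that $\operatorname{Re}(e^{is}\Omega)$ is a positive contact form for every $s\in\R$.
\end{definition}

\begin{proposition}\label{prop:skew}
A closed connected 3-manifold with a rotating pair carries a skew $\R$-covered Anosov flow, and an Anosov Reeb flow.
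\end{proposition}

\begin{proof}
Theorem~\ref{thm:Ho} gives a path of Anosov fields $X_s$ spanning $\ker\alpha\cap\ker\operatorname{Re}(e^{is}\Omega)$, with $X_\pi=-X_0$. By structural stability, some homeomorphism $h$ homotopic to the identity takes the oriented orbits of $X_0$ to those of $-X_0$.

Suppose $X_0$ is not transitive. Then $h$ takes an attractor to a repeller, and the two are separated by incompressible tori \cite{Br}. A lift of $h$ moves points a bounded distance. Hence a lifted weak unstable leaf of the attractor stays in a bounded neighborhood of one lifted torus. This neighborhood has quadratic growth. The leaf has exponential growth and meets each foliation box in at most one plaque, which is a contradiction.

So $X_0$ is transitive. Every periodic orbit is freely homotopic to the inverse of a periodic orbit, so it is a corner of a lozenge \cite{Fe}. A transitive Anosov flow that is not skew has periodic orbits that are not corners \cite[Section 2]{BFM}. Thus $X_0$ is skew, and by \cite{Ma} it is orbit equivalent to an Anosov Reeb flow.
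\end{proof}

\section{Gluing bicontact plugs in finite covers}\label{s:glue}

We fix an affine structure on each torus $T$, and represent a class in $H^1(T;\Z)$ by an affine map $T\to\R/2\pi\Z$.

\begin{definition}
A \textbf{plug} is a compact 3-manifold with a rotating pair such that, near each boundary torus $T$,
\begin{equation}\label{eq:collar}
\alpha=dG-r\sigma,\qquad \Omega=e^{iG}(dr+i\sigma),\qquad dG\wedge dr\wedge\sigma>0 .
\end{equation}
Here $r\le0$ is a collar coordinate, $\sigma$ is a constant 1-form on $T$, and $G\in H^1(T;\Z)$ is the \textbf{boundary class}.
\end{definition}

Finite covers of plugs are plugs. Passing to $(-\alpha,\overline\Omega)$ changes the sign of all boundary classes. The next lemma is our version of the gluing theorem of \cite{PS}.

\begin{lemma}\label{lem:glue}
If two plugs are attached along tori with equal boundary classes, their union is a plug.
\end{lemma}

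\begin{proof}
Use a coordinate $r$ across the torus, negative on the first side. After translating the gluing map, both sides have the form \eqref{eq:collar} with the same $G$ and with forms $\sigma_1,\sigma_2$. Let $k(r)$ equal $r\sigma_1$ for $r\le-\eps$ and $r\sigma_2$ for $r\ge\eps$, with derivative $\sigma(r)$ in the segment $[\sigma_1,\sigma_2]$. Put
\[
\alpha=dG-k(r),\qquad \Omega=e^{iG}\bigl(dr+i\kappa(r)\sigma(r)\bigr),\qquad \kappa>0 .
\]
Then $\alpha\wedge d\alpha=-(dG-k)\wedge dr\wedge\sigma<0$ for small $\eps$, and $\Omega$ vanishes on $\ker d\alpha$. For $\beta=\operatorname{Re}(e^{is}\Omega)$,
\[
\beta\wedge d\beta=\kappa\,dG\wedge dr\wedge\sigma+\kappa^2\sin^2(G+s)\,\sigma\wedge dr\wedge\sigma' .
\]
Take $\kappa$ small on $[-\eps,\eps]$ and equal to $1$ outside $[-2\eps,2\eps]$.
\end{proof}

Let $M$ be mixed. Shrink its hyperbolic pieces so that they are disjoint, and call the components of their complement \textbf{graph blocks}. A graph block is a union of Seifert pieces or a product $T^2\times I$. By a \textbf{block} we mean a hyperbolic piece or a graph block.

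A \textbf{labelled cover} of a block or piece $N$ is a finite cover, possibly disconnected, with a label in $H^1(T;\Q)$ on each boundary torus lying over $T\subset\partial N$. Its \textbf{law} on $T$ is the probability distribution of these labels, each torus being weighted by its degree over $T$. Disjoint unions realize all rational convex combinations of laws. A labelled cover is \textbf{realizable} if a further finite cover is a plug whose boundary classes are the pullbacks of the labels. For $T^2\times I$ we ask instead that the two ends of each component have the same label.

\begin{theorem}[Gluing in covers]\label{thm:glue}
Suppose each block of $M$ has a labelled cover, and the two laws on each torus agree. Then further covers of these assemble into a finite cover of $M$ in which the labels match. If they are realizable, some finite cover of $M$ carries a rotating pair.
\end{theorem}

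\begin{proof}
By \cite[Proposition 4.2]{DLW}, for every sufficiently divisible $m$ each of the given covers has a further cover whose boundary tori correspond to the subgroups $m\,\pi_1T$. Take copies so that the laws are unchanged and all blocks are covered with the same degree. Each label then occurs equally often on the two sides of $T$. Pair off tori with equal labels, and apply Lemma~\ref{lem:glue}.
\end{proof}

The same proof assembles covers of Seifert pieces into a cover of a graph block. It is enough that the laws agree after changing the signs of some labels, since we can add to each cover a copy with all labels negated.

After passing to a finite cover, we always assume the following.
\begin{enumerate}
\item[(P1)] $H^1(M)\to H^1(T)$ is onto for every JSJ torus $T$.
\item[(P2)] Every Seifert piece is $\Sigma\times S^1$ with $\Sigma$ of positive genus.
\item[(P3)] The JSJ graph and the graph of blocks have no loops or multiple edges.
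\end{enumerate}
For (P1), $\pi_1M$ is virtually special \cite{PW}, so its torus subgroups are virtual retracts \cite{Mi}. Property (P2) is standard \cite{AFW}, and (P3) comes from covers of the two graphs.

\section{Plugs on surface bundles and on graph manifolds}\label{s:plugs}

For a Seifert piece $\Sigma\times S^1$, write a class on a boundary torus $T$ as $(x,y_T)$. Here $x$ is its value on $S^1$ and $y_T$ its value on the oriented boundary of $\Sigma$.

\begin{proposition}[Bundle plugs]\label{prop:bundle}
\leavevmode
\begin{enumerate}
\item Let $K$ be a fibered cone of a cusped manifold $N$ whose fibers have trivial tangent plane bundle over $N$. There is $\delta\in H^1(\partial N;\Z)$ with the following property. For each compact $K_0\subset K$ and all large $s$, the labels $F|_{\partial N}+\delta$ are realizable for every rational $F\in sK_0$.
\item On $\Sigma\times S^1$, rational labels $(x,y_T)$ with $x\ne0$ and $\sum_Ty_T=\sign(x)\chi(\Sigma)$ are realizable.
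\end{enumerate}
\end{proposition}

\begin{proof}
Let $q:N\to S^1$ be a fibration in $K$, affine near the boundary, with fiber $S$. On each boundary torus choose $\sigma$ with $dq\wedge dr\wedge\sigma>0$. A trivialization gives a positively oriented complex coframe $\omega$ of the fibers, which we may take equal to $e^{i\delta}(dr+i\sigma)$ near $\partial N$. By Poincar\'e--Hopf, $\int_{\partial S}d\delta=2\pi\chi(S)<0$. The same $\delta$ serves for all of $K$, since its fibrations are transverse to a common flow.

By Stokes' theorem the form $d\delta-r\sigma$ extends over a fiber to a form with negative differential. This condition is convex. As in \cite{TW}, a partition of unity in $q$ therefore gives a 1-form $\zeta$ on $N$, equal to $d\delta-r\sigma$ near $\partial N$, with $d\zeta<0$ on all fibers. Let $R$ span $\ker d\zeta$ with $dq(R)=1$, and extend $\omega$ by $\omega(R)=0$. For a circle valued map $F$, affine near the boundary, put
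\[
\alpha=dF+\zeta,\qquad \Omega=e^{iF}\omega .
\]
If $dF(R)$ is large, $\alpha$ is a negative contact form with Reeb field parallel to $R$. For $\beta=\operatorname{Re}(e^{is}\Omega)$,
\[
\beta\wedge d\beta=dF(R)\;dq\wedge\operatorname{Re}\omega\wedge\operatorname{Im}\omega+O(1),
\]
with an error bounded independently of $F$ and $s$. So we have a plug with boundary class $F+\delta$. This applies to all large multiples of classes near $[dq]$, and finitely many $q$ suffice for $K_0$. A rational $F$ becomes integral in a finite cover.

For (2), take $\omega$ and $\zeta$ pulled back from $\Sigma$. Then $\zeta(R)=0$ and the error term vanishes, so every $x>0$ is allowed. Negate the plug to get $x<0$.
\end{proof}

A framed fibration satisfies the hypothesis of (1) in a finite cover, since a torsion Euler class dies in one.

\begin{proposition}[Graph blocks]\label{prop:graph}
Let $B$ be a graph block. There are finitely many hyperplanes in $H^1(M)$, and for each complementary chamber there are laws $\nu_T$, $T\subset\partial B$, with the following property. For rational $\psi$ in a compact subset of the chamber and all large integers $s$, some realizable labelled cover of $B$ has as its laws the translates of the $\nu_T$ by $s\psi|_T$.
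\end{proposition}

\begin{proof}
The case $T^2\times I$ is trivial. Otherwise call a piece $S$ of $B$ outer if it meets $\partial B$, and inner if not. Write $\chi_S$ for the Euler characteristic of its base and $x_S$ for the value of a class on its fiber.

Among the classes on $B$ that agree with $\psi$ on $\partial B$, minimize $\sum|\chi_S||x_S|$, and take a minimizer in the relative interior of the set of minimizers. Linear programming duality gives rational numbers $c_S$, with $c_S=\sign x_S$ if $x_S\neq0$ and $|c_S|<1$ otherwise, such that
\begin{equation}\label{eq:LP}
\textstyle\sum_S c_S\chi_S\,x_S(\eta)=0\quad\text{for all }\eta\in H^1(B)\text{ vanishing on }\partial B .
\end{equation}
Off finitely many hyperplanes we can take the minimizer to be locally linear in $\psi$ and the $c_S$ locally constant. By (P1) we can also assume $x_S\neq0$ on outer pieces.

A class on the torus $T$ between $S$ and $S'$ is determined by its values $x,x'$ on the two fibers. Seen from $S$, its coordinate $y_T(x,x')$ is linear, and the coefficient of $x'$ is nonzero. By Poincar\'e duality, \eqref{eq:LP} is the solvability condition for the problem of finding classes on the tori of $B$ that have, on each piece $S$, a common fiber value $\xi_S$ and $\sum_Ty_T=c_S\chi_S$. Fix a rational solution.

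For each piece $P$ with $x_P=0$, let $b_P=\pm1$ be an independent random sign with mean $c_P$. Choose a shortest path $P=P_0,\dots,P_m$ to an outer piece, and say that these pieces know $b_P$. Put
\[
X_S=sx_S+\xi_S+\sum_{S\text{ knows }b_P}a_{S,P}(b_P-c_P),
\]
and let $E_S$ be expectation conditional on the signs known to $S$. We want, for each inner piece $S$,
\begin{equation}\label{eq:inner}
\textstyle\sum_T y_T(X_S,E_SX_{S'})=\sign(X_S)\,\chi_S .
\end{equation}
Suppose that $\sign X_S$ is $b_S$ when $x_S=0$, and $c_S$ otherwise. Then the constant terms in \eqref{eq:inner} agree. By (P3), the coefficient of $b_P-c_P$ in the equation at $P_j$ determines $a_{P_{j+1},P}$ from the preceding coefficients, and $a_{P,P}$ is free. Choose the $a_{P,P}$ in order of decreasing distance from $\partial B$, each so large that $\sign X_P=b_P$. For large $s$ the remaining signs are also as supposed.

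Label each interior torus by $(X_S,X_{S'})$. On an outer piece choose the values $y_T$ along $\partial B$, depending only on the known signs, so that \eqref{eq:inner} holds there too. The labels on $\partial B$ are then $s\psi|_T$ plus a random term independent of $s$ and $\psi$.

By (P2), each piece has cyclic covers of every degree that are trivial over its boundary. For each value of the known signs, label such a cover according to the conditional laws. It is realizable by \eqref{eq:inner} and Proposition~\ref{prop:bundle}(2). After averaging over the signs, the laws agree across each interior torus, so these covers assemble.
\end{proof}

\section{Framed fibrations with prescribed boundary values}\label{s:fib}

The aim of this section is the following statement.

\begin{theorem}[Prescribing the boundary]\label{thm:cusped}
Let $N$ be a cusped manifold such that $H^1(N)$ surjects onto the cohomology of each cusp. Fix a cusp $T$ and $0\ne a\in H^1(T;\Q)$. For arbitrarily small rational $\theta>0$ there are a finite cover of $N$ and a rational class $g$ on it with the following properties.
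\begin{enumerate}
\item On a fraction $\theta$ of the cusps over $T$, counted by degree, $g$ restricts to $a$. On another fraction $\theta$ it restricts to $-a$. It vanishes on all other cusps.
\item $H^1(N)$ is covered by finitely many closed rational polyhedral cones. To each of them corresponds a further finite cover with a framed fibered cone $K$ such that, for $\psi$ in the cone and $\tau/|\psi|$ large, $\tau g+\psi$ has the boundary values of a class in $\overline K$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Kleinian groups.} We use the following facts about a finite volume hyperbolic 3-manifold group; see also \cite{AFW}. It is virtually compact special \cite{Ag13,Wi}. A finitely generated subgroup is geometrically finite or a virtual fiber. Geometrically finite subgroups are virtual retracts \cite{CDW}. Finitely generated subgroups and their double cosets are separable \cite{MM}. Convex manifolds glued along overlaps that are sufficiently far apart have a convex thickening, so the amalgam of their groups embeds and is geometrically finite \cite{BC}.

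We also use this case of \cite[Proposition 4.6]{GM}. The peripheral subgroups are the cusp groups, possibly together with finitely many maximal loxodromic cyclic groups.
\begin{enumerate}
\item[(F)] Let $H$ be geometrically finite. Suppose it meets conjugates of the cusp groups in trivial or cyclic groups, and conjugates of the loxodromic peripheral groups trivially. In each peripheral group kill a cyclic subgroup whose nontrivial elements are sufficiently far from these intersections. Then $H$ injects into the quotient.
\end{enumerate}

\noindent\textbf{Guts.} Write $\|\cdot\|$ for the Thurston norm \cite{Th}. It is multiplicative under covers and is half the Gromov norm \cite{Ga}. Put $f_\phi(\eta)=\frac{d}{d\eps}\big|_{0^+}\|\phi+\eps\eta\|$. To \textbf{perturb} $\phi$ by $\eta$ is to replace it by $\phi+\eps\eta$ for small $\eps>0$. The closure of the new Thurston cone contains the old one.

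Consider a sequence of taut sutured decompositions of $N$ along surfaces dual to the restrictions of integral classes $\eta_1,\dots,\eta_k$, interspersed with decompositions along product annuli and discs. Finish by cutting along essential product discs until none remain. We call the components that are not products \textbf{guts} of the class $\phi$ obtained by perturbing $\eta_1$ successively by $\eta_2,\dots,\eta_k$. Their groups are nontrivial, inject into $\pi_1N$, and lie in every $\ker\eta_j$. The whole sequence lifts to finite covers.

\begin{proposition}\label{prop:guts}
Guts have a complexity, with values in a well-ordered set, and the following hold.
\begin{enumerate}
\item When $\phi$ is perturbed by a rational class $\eta$, each gut on which $\eta$ vanishes may be left unchanged. Every other gut is \textbf{cut}: it is replaced by guts inside it of smaller complexity.
\item If there are no guts, $\phi$ is fibered.
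\item $f_\phi(\eta)$ is a linear function plus a sum, over the guts $X$, of functions of $\eta|_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the existence of a taut decomposing surface in each nonzero class, together with the decrease of complexity; see \cite[Section 4]{Ga}, \cite[Theorems 2.6 and 4.17]{Sc} and \cite[Section 3]{FK}.

For the rest we quote Duan \cite{Du}. A taut decomposition dual to $\eta$ replaces the universal $L^2$-torsion by its $\eta$-leading term, and a class is fibered exactly when its leading term is trivial. Product decompositions do not change the torsion. So the $\phi$-leading term of the torsion of $N$ is the product of the torsions of the guts, which gives (2). The polytope of the torsion of $N$ is the dual Thurston ball, up to scale and translation \cite{FL}. Leading terms correspond to faces, which gives (3).
\end{proof}

Let $C(N)$ be the kernel of $H^1(N)\to H^1(\partial N)$. Call $\phi$ \textbf{balanced} if it minimizes the norm on $\phi+C(N)$. Equivalently, its dual face in $H_1(N)$ contains a class coming from $\partial N$. This depends only on the Thurston cone of $\phi$ and passes to finite covers. On a fibered cone the norm is evaluation of the Euler class, up to sign. Hence \emph{a balanced fibered class is framed}.

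\medskip
\noindent\textbf{Placing a cusp in a fiber.}

\begin{lemma}\label{lem:slide}
Let $\Theta$ and $P$ be taut surfaces with classes in a common closed Thurston cone, and let $c_j\subset\Theta$ be disjoint simple closed curves. For large $k$, the $c_j$ can be isotoped simultaneously to meet the taut double curve sum $P+k\Theta$ in exactly $|P\cdot c_j|$ points. If $P\cdot c_j=0$, then $c_j$ can also be isotoped onto this sum, with the same surface framing.
\end{lemma}

\begin{proof}
In $c_j\times I\subset\Theta\times I$, follow a middle sheet of the sum. It moves up or down one level at each crossing with $P$, according to the sign. It closes up if the signs add to zero. Otherwise close it by a vertical segment.
\end{proof}

\begin{proposition}\label{prop:level}
Let $\lambda$ be a slope on a cusp $T$ of a cusped manifold $N$. Some finite cover of $N$ is obtained from a surface bundle by drilling a nonempty family of essential simple closed curves lying in fibers. The drilled cusps lie over $T$, and their surface framing is $\lambda$.
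\end{proposition}

\begin{proof}
\emph{Step 1: a closed surface containing the core.} By \cite[Theorem 7.3]{CF} there is an immersed cusped quasi-Fuchsian surface $R$ with slope $\lambda$. We may assume it has at least two boundary curves. Take two copies of $R$, and attach corresponding boundary curves, far apart, to a common large torus covering the cusp. By \cite{BC} the resulting complex $Z$ has a geometrically finite group, whose parabolics are conjugate into these tori. Form the free product with a distant rank two parabolic group $P_0$. Pass to a finite cover in which $Z$ embeds, its tori are cusps, and the fundamental group retracts onto $\pi_1Z*P_0$.

Fill each torus of $Z$ along a long slope that meets each of its two curves once. We obtain a cusped manifold $Y$. The two copies of $R$ extend across the solid tori to a closed surface $S_0$ containing all the cores. Fix a core $\gamma$ with framing $\lambda$; it does not separate $S_0$. The retraction descends to a retraction $\pi_1Y\to Q=\pi_1S_0$ killing $P_0$, so $S_0$ is taut. Also $Q$ has no parabolics: an innermost annulus from a cusp to $S_0$ would exhibit a new parabolic in $\pi_1Z$. Thus $Q$ is convex cocompact.

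Pull back from $Q$ a class $\eta$ with $\eta(\gamma)>0$. By Lemma~\ref{lem:slide}, for large $n$ the classes $n[S_0]\pm\eta$ have taut representatives $\Sigma^\pm$ that meet every core with constant sign. Each shares a closed cone with $S_0$. They miss the cusp of $P_0$, so their components are geometrically finite.

\emph{Step 2: crossing $\gamma$ in both directions.} In $\mathbb H^3$ choose a lift $\tilde\gamma\subset\tilde S_0$ and lifts $\tilde\Sigma^\pm$ crossing it, with stabilizers $P^\pm$. The group $B^\pm=Q\cap P^\pm$ acts cocompactly on the overlap $O^\pm$ of fixed neighborhoods of the convex hulls of $Q$ and $P^\pm$. No power of $\gamma$ lies in $P^\pm$, by intersection numbers. Translate $\tilde\Sigma^-$ by a high power of $\gamma$. Then $B^+$ and $B^-$ generate a free product, whose translates of $O^+$ and $O^-$ are pairwise far apart. The only lifted cores that meet translates of both are the translates of $\tilde\gamma$.

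By separability of subgroups and double cosets, these two properties persist for some finite index subgroup $Q'<Q$ containing $B^+*B^-$. We may also assume that $B^\pm$ are carried by disjoint subsurfaces $S^\pm$ of $\tilde S_0/Q'$. Choose finite index subgroups $P_1^\pm<P^\pm$ containing $B^\pm$ whose translates of $O^\pm$ are far apart. By \cite{BC},
\[
J=P_1^+*_{B^+}Q'*_{B^-}P_1^-
\]
is a geometrically finite subgroup of $\pi_1Y$. A lifted core meeting $J$-translates of both $\tilde\Sigma^+$ and $\tilde\Sigma^-$ runs for a long time near a translate of the hull of $Q$. Only finitely many $Q$-orbits of cores come near that hull, so it stays near it forever. It is therefore a translate of $\tilde\gamma$.

Take a finite cover $Y_1$ whose group retracts onto $J$, and in which the finitely many $J$-orbits of cores meeting $\tilde\Sigma^\pm$ remain distinct. Let $S,\Sigma_1,\Sigma_2,\gamma_0$ be the images of $\tilde S_0,\tilde\Sigma^+,\tilde\Sigma^-,\tilde\gamma$. Then $\gamma_0$ is the only core meeting both $\Sigma_1$ and $\Sigma_2$. We claim that
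\begin{equation}\label{eq:add}
\|S+\Sigma_1+\Sigma_2\|=\|S\|+\|\Sigma_1\|+\|\Sigma_2\| .
\end{equation}
Indeed, by duality there are classes $c^\pm\in H^2_b(\pi_1Y)$ of norm one that attain the Gromov norm on both $S_0$ and $\Sigma^\pm$. They are then also maximal on every essential subsurface of $S$. Split $J$ along the curves $\partial S^+$. One vertex group is $P_1^+$, and another contains $P_1^-$. Use $c^+$ on the first and $c^-$ on all the others. The edge groups are amenable, so these classes extend to a class of norm one on $J$ \cite{Buc}. Its pullback under the retraction is maximal on all three surfaces, which proves \eqref{eq:add}.

Drill all cores of $Y_1$ except $\gamma_0$, obtaining a cusped manifold $Y'$. It is a finite cover of $N$ with one cusp filled. Capping off meridians shows that drilling raises the norm of a class $F$ by at least $\sum|F(\gamma_j)|$, summed over the drilled cores. Equality holds for $S$, $\Sigma_1$ and $\Sigma_2$. No drilled core meets both $\Sigma_1$ and $\Sigma_2$, so \eqref{eq:add} holds in $Y'$ as well.

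Choose $b_1,b_2>0$ so that $F=S+b_1\Sigma_1+b_2\Sigma_2$ vanishes on $\gamma_0$. By \eqref{eq:add}, perturbing $\Sigma_1$ by $F$ gives a class in the cone of $F$. So $F$ has guts on which $[\Sigma_1]$ vanishes. Their groups contain no conjugate of a power of $\gamma_0$. They are geometrically finite, since $[\Sigma_1]$ is not fibered.

\emph{Step 3: fibering.} Fill the cusps of $Y'$ to get a closed hyperbolic orbifold, and then kill a deep power of $\gamma_0$. The quotient is virtually special, by \cite{Ag13} and the malnormal special quotient theorem \cite{Wi}, and the cusp groups have infinite image. So some finite cover of $Y'$ has a class that vanishes on all lifts of $\gamma_0$ and is nonzero on every cusp. Pass to this cover and perturb $F$ by that class. The gut groups now satisfy the hypothesis of (F), with the lifts of $\gamma_0$ as additional peripheral groups.

Form such a quotient again, now so that the gut groups inject. By \cite{Ag08} it has a tower of finite index normal subgroups with trivial intersection, each containing the kernel of the rational abelianization of the preceding one. At each level, perturb by classes from the quotient until they all vanish on all guts. This takes finitely many steps, since the complexity decreases. The guts then lift homeomorphically to the next level. If guts remained at all levels, K\"onig's lemma would give one that lifts homeomorphically forever, and its group would be trivial.

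We thus reach a fibered class that vanishes on all lifts of $\gamma_0$ and has the preimage of $S$ in its closed cone. These lifts lie on that preimage. Lemma~\ref{lem:slide} puts them on fibers, with framing $\lambda$.
\end{proof}

\noindent\textbf{A class with compact guts.} We begin the proof of Theorem~\ref{thm:cusped}. Apply Proposition~\ref{prop:level} with $\lambda=\ker a$, and rename the cover $N$. Let $S$ be the fiber. We call the drilled curves \textbf{cores}, and the cusps coming from $\partial S$ \textbf{vertical}. The infinite cyclic cover $\widetilde N$ is $S\times\R$ minus the lifted cores, with deck generator $t$. Write $N_k=\widetilde N/t^k$.

After a cover of the bundle, some core is nonseparating. After a cover that is dual to this core modulo 2 on the fiber, two cores divide a fiber into halves $S^+$ and $S^-$ exchanged by a deck transformation. We may assume that no other core lies in this fiber, and that the monodromy preserves each component of $\partial S$. Let $\Gamma$ be the surface $S^+\cup(-S^-)$, and put
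\[
g=[\Gamma]-[t^L\Gamma]\in H^1(N_{2L}).
\]
This class vanishes on all cusps but four. On those it takes two opposite values with kernel $\lambda$. After scaling, it satisfies Theorem~\ref{thm:cusped}(1), with $\theta$ proportional to $1/L$.

If $\mu$ is the meridian of a core, filling along $\mu+k\lambda$ only composes the monodromy with a power of a Dehn twist. Fill all cores this way, and cone off the curves $\partial S$ with order $m$. For large $k$ and $m$ we obtain a closed fibered hyperbolic orbifold, which we call a \textbf{closed filling}.

\begin{lemma}\label{lem:gate}
For suitable arbitrarily large $L$, the class $g$ is balanced. It has guts each of which is either \textbf{peripheral}, meaning contained in a collar of a vertical cusp, or \textbf{compact}, meaning that it lifts to $\widetilde N$.
\end{lemma}

\begin{proof}
Classes in $C(N_k)$ extend over the cores, so $\dim C(N_k)\le b_1(S)+1$. For sufficiently divisible $L$ we therefore have $C(N_{2L})=C(N_L)$. Then $t^L$ fixes this space and negates $g$. The convex function $\eta\mapsto\|g+\eta\|$ on it is even, so $g$ is balanced.

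Next we show that $\|g\|=2|\chi(S)|$ for large $L$. Fix a closed filling of $N$ whose fiber $\overline S$ has $|\chi(S)|-|\chi^{\rm orb}(\overline S)|<\frac12$, and a manifold cover of it. Lift a taut surface for $g$ to the corresponding cover of degree $2L$, compress it there, and pleat it. Its area and boundary length are bounded independently of $L$, and the injectivity radius is bounded below. So its components have bounded diameter, and for large $L$ none joins the two levels.

Project the components near one level to the fiber. They have degrees $d+1$ and $d-1$ over the two halves, for some $d$. Since the halves have equal Euler characteristic, these components have complexity at least that of the fiber. Hence $\|g\|\ge2|\chi^{\rm orb}(\overline S)|$, and integrality gives the claim.

The two copies of $\Gamma$ divide $N_{2L}$ into two slabs. Tube them along the vertical cusps in the first slab and push the result into that slab. Do the same for the second. This gives two disjoint taut surfaces dual to $g$. Their complement consists of the two slabs and of a region made of products attached to collars of the vertical cusps. Product annuli cut off these collars.
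\end{proof}

\noindent\textbf{Cutting compact guts.} Call a class on $\widetilde N$ \textbf{local} if it is dual to a compact surface that misses $\partial S\times\R$. Summing its translates under $t^k$ gives a class on $N_k$ that vanishes on the vertical cusps.

\begin{lemma}\label{lem:detect}
If all local classes vanish on a loop $h$ in $\widetilde N$, then the projection of $h$ to $S$ has zero algebraic intersection with the projection of every lifted core $c$.
\end{lemma}

\begin{proof}
The characteristic polynomial of the monodromy gives a relation $\sum_{j=0}^da_j[t^jc]=0$ in $H_1(S)$, with $a_0a_d\ne0$. A compact 2-chain with this boundary defines a local class $w$. Let $b_j$ be the intersection number of $h$ with the vertical annulus rising from $t^jc$ to $+\infty$. The 2-chain together with these annuli is a locally finite cycle, which bounds the region above it. Hence $\sum_ja_jb_{i+j}=\pm(t^iw)(h)=0$ for all $i$. Since $b_j=0$ for large $j$, all the $b_j$ vanish. For $j\ll0$, $b_j$ is the intersection number of $h$ and $t^jc$ in $S$. These numbers satisfy the same recurrence, so they all vanish.
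\end{proof}

\begin{lemma}\label{lem:noise}
Let $\phi$ be balanced, with all guts compact or peripheral. Suppose some local class is nonzero on a lift of a compact gut $X$. Then a sequence of cyclic covers and perturbations leads to a balanced class for which every lift of $X$ has been cut.
\end{lemma}

\begin{proof}
Let $w_0$ be the local class. Choose $n$ so large that on each lifted compact gut at most one of the classes $t^{jn}w_0$ is nonzero, and so that $C(N_{nk})=C(N_n)$ for all $k$. We treat in turn the $n$ residue classes of translates of $w_0$. In one round, call the current cyclic cover $N$ and put $C=C(N)$. Let $w\in H^1(N)$ be the sum of the translates in the given residue class. It suffices to cut all lifts of all guts on which $w\neq0$.

First perturb $\phi$ into the relative interior of the set of minimizers in $\phi+C$. Then $f=f_\phi$ is invariant under a subspace of $C$, and positive on the rest of $C$.

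On $N_k$ write $w=w_1+\dots+w_k$, with one term for each sheet. At most one $w_i$ is nonzero on any gut. By Proposition~\ref{prop:guts}(3), for fixed $\eta\in C$ the derivative of the norm in the direction $\eta+\sum\tau_iw_i$ is a sum of functions of the single variables $\tau_i$. Cyclic symmetry, and the case where all $\tau_i$ are equal, identify this derivative as
\begin{equation}\label{eq:sum}
\textstyle\sum_i f(\eta+\tau_iw).
\end{equation}

The convex function $\eta\mapsto\int_{-1}^1f(\eta+\tau w)\,d\tau$ attains its minimum on $C$. At a minimum $\eta$, cut $[-1,1]$ into finitely many open intervals. On each of them we can ask that $\eta+\tau w$ have a constant subdifferential $D_j$ and be nonzero on every gut where $w\neq0$. Minimality says that some convex combination of points of the $D_j$ vanishes on $C$.

All the cones and polytopes involved are rational. So we may choose $\eta$, one point of each interval, and the coefficients of the combination to be rational, keeping these properties. Let $k$ be a common denominator of the coefficients, and let the $\tau_i$ list the chosen points with the corresponding multiplicities. Then $\eta$ minimizes \eqref{eq:sum} over $C=C(N_k)$. Perturbing by $\eta+\sum\tau_iw_i$ thus gives a balanced class, and it cuts the required guts.
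\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cusped}]
It remains to prove (2). Let $\psi$ be a small class pulled back from the original manifold. Since $g$ is balanced, the piecewise linear function $\eta\mapsto f_g(\psi+\eta)$ is bounded below on $C(N_{2L})$, and so has a minimum. Hence $g+\psi$ has the boundary values of a class in a balanced Thurston cone whose closure contains $g$. There are finitely many such cones.

By density, we need only those cones that contain a class $\phi$ which is nonzero on the slope $\lambda$ of every core and on every component of $\partial S$. Here we use the surjectivity hypothesis. It is enough to turn such a rational $\phi$, by covers and perturbations, into a balanced fibered class. The closure of the resulting cone then contains the whole cone of $\phi$.

Obtain guts for $\phi$ by perturbing $g$ by $\phi$. They are compact or peripheral. The compact ones have geometrically finite groups, because $g$ vanishes on a cusp and is not fibered. Their parabolic slopes lie in $\ker\phi$, so they differ from $\lambda$ and from $\partial S$. By (F) these groups inject into the group of some closed filling, and so into its fiber group. Fix this filling.

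Its monodromy is pseudo-Anosov, so the projections of two suitable lifted cores fill the fiber. Pass to a manifold cover in which the square complex dual to these two curves is special \cite{HW}. Let $\pi_0$ be the fiber group of this cover. Given $\pi_i$, let $\pi_{i+1}$ consist of the loops in the corresponding cover of the fiber that have even intersection with the projection of every lifted core. These subgroups have finite index and are invariant under the monodromy.

We have $\bigcap\pi_i=1$. Indeed, we may choose the special cover so that reading off crossings embeds $\pi_0$ in a right-angled Coxeter group \cite{HW}. That group has a tower of reflection subgroups with trivial intersection, each defined in the preceding one by the parity of crossings with a family of walls \cite[proof of Theorem 2.2]{Ag08}. By induction $\pi_i$ lies in the $i$-th of these.

At level $i$, apply Lemma~\ref{lem:noise} to each compact gut that is detected by a local class. This lowers the largest complexity of a detected gut, and undetected guts remain undetected. After finitely many repetitions none is detected. By Lemma~\ref{lem:detect}, all compact guts then lift homeomorphically to a cover with fiber group $\pi_{i+1}$. By K\"onig's lemma and $\bigcap\pi_i=1$, no compact guts remain at some finite level.

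Classes in $C$ vanish on the peripheral guts. So $f_\phi$ is now linear on $C$, and being nonnegative it is zero there. The entire dual face therefore comes from the boundary, and every further perturbation is balanced. Cusp groups inject into homology, so finitely many perturbations remove the peripheral guts. The result is balanced and fibered.
\end{proof}

\section{Exact matching of boundary laws}\label{s:match}

This section contains no topology. Let $V=\R^d$, and let $p_i:V\to\R^2$ be finitely many linear maps with $p_i(\Z^d)=\Z^2$. Let $O\subset V$ be a connected finite union of bounded convex open sets, and let $O'$ be $O$ minus finitely many hyperplanes. Let $\rho$ be a continuous probability density with support $\overline O$ that is positive on $O'$.

For $n$ in a sequence tending to infinity, let $\cE_n$ and $\cF_n$ be sets of tuples $(\mu_i)$ of finitely supported probability measures on $\frac1n\Z^2$ with rational weights. We assume both are closed under rational convex combinations. Write $[x]$ for a point mass. A tuple $(f_i)$ of continuous compactly supported densities is a \textbf{limit} of $\cE_n$ if it is the uniform limit of the functions $n^2\mu_i(\{x\})$ for some tuples in $\cE_n$, whose supports eventually lie in any given neighborhood of $\supp f_i$. Limits of $\cF_n$ are defined likewise.

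\begin{lemma}[Matching]\label{lem:match}
Assume the following.
\begin{enumerate}
\item[(a)] For large $n$, $\cE_n$ contains $([p_i\psi])_i$ for all $\psi\in\overline O\cap\frac1n\Z^d$. For each $i$ and $a\in\Z^2$ there are $\vartheta,r>0$ such that, for large $n$ and all $s\in[0,r]\cap\frac1n\Z$, this tuple stays in $\cE_n$ when its $i$-th entry $[x]$ is replaced by
\[
(1-2\vartheta)[x]+\vartheta[x+sa]+\vartheta[x-sa].
\]
\item[(b)] The tuple $(p_{i*}\rho)$ is a limit of $\cF_n$.
\item[(c)] Suppose affine functions $\ell_i$ satisfy $\sum\int\ell_i\,(f_i-f_i')\ge0$ for all limits $f$ of $\cE_n$ and $f'$ of $\cF_n$ supported in the sets $p_i(O')$. Then every $\ell_i$ is constant.
\end{enumerate}
Then, for some $n$, $\cE_n\cap\cF_n$ contains a tuple supported in any prescribed neighborhoods of the sets $p_i(\overline O)$.
\end{lemma}

\begin{proof}
For each $y\in p_i(\overline O)$ there are $a\in\Z^2$ and an arbitrarily small $s>0$ with $y-sa$ and $y-2sa$ in $p_i(O')$. By compactness, finitely many pairs $(a,s)$ allowed in (a) serve for all $y$ in a small compact neighborhood $K_i$ of $p_i(\overline O)$. We consider only tuples supported in the $K_i$, and suppose that $\cE_n\cap\cF_n$ contains none.

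For each $n$ take finite subsets of $\cE_n$ and $\cF_n$. Include the tuples of (a) for the finitely many directions used in this proof, and an approximant $\mu'$ of $(p_{i*}\rho)$. Include also approximants of a growing initial segment of a countable dense family of the limits in (c). The two convex hulls are disjoint rational polytopes. So there are functions $h_i$ on $K_i\cap\frac1n\Z^2$ and a number $m$ such that $\langle h,\mu\rangle=\sum\int h_i\,d\mu_i$ is at least $m$ on the first set and less than $m$ on the second. Put
\[
Q(\psi)=\textstyle\sum_ih_i(p_i\psi)-m\ge0,\qquad \Delta_vh(x)=h(x+v)-2h(x)+h(x-v).
\]
By (a), with a constant independent of $n$,
\begin{equation}\label{eq:convex}
\Delta_{sa}h_i(p_i\psi)\ge-C\,Q(\psi).
\end{equation}

All norms below are $L^1$ norms for normalized counting measure. Fix a continuous probability density $\rho_0$ supported in a ball in $O'$, and let $D_i=p_i(\supp\rho_0)$. Add constants so that $h_i$ has mean zero on $D_i$, and set
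\[
\mathcal N=\textstyle\sum_i\bigl(\|h_i\|_{D_i}+\|h_i^-\|_{K_i}\bigr),\qquad h_i^-=\max(-h_i,0).
\]

\emph{Step 1: $Q$ is small.} Let $\rho_n=\max(\rho-\eps_n,0)+c_n\rho_0$, where $c_n$ makes the lattice sum equal to one. Let $\eps_n\to0$ so slowly that the marginals of the first term are bounded above by the $\mu_i'$. The differences tend to zero uniformly, and $c_n\to0$. If $\mu$ is the tuple of marginals of $\rho_n$, then
\[
0\le\int Q\rho_n<\langle h,\mu-\mu'\rangle\le o(1)\,\mathcal N .
\]
So $\mathcal N>0$, and we scale to $\mathcal N=1$. Then $Q\to0$ in $L^1_{\rm loc}(O')$.

\emph{Step 2: the $h_i$ converge to affine functions.} Put $H_i=h_i\circ p_i$. Let $v$ be a basis vector $e_k$ or a sum $e_k+e_l$. We have $\sum_i\Delta_{sv}H_i=\Delta_{sv}Q$, and \eqref{eq:convex} bounds each term from below. Hence
\begin{equation}\label{eq:two}
|\Delta_{sv}H_i(\psi)|\le C\bigl(Q(\psi-sv)+Q(\psi)+Q(\psi+sv)\bigr)
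\end{equation}
for small $s$, whenever the three points lie in $O'$.

An $L^1$ bound near two of these points gives one near the third. Starting from $\supp\rho_0$ and moving in coordinate directions, we can step over the hyperplanes and reach every point of $O'$. So $H_i$ is bounded in $L^1_{\rm loc}(O')$. Averaging \eqref{eq:two} over $s$, for each $e_k$ in turn, shows that $H_i$ differs by $o(1)$ from its average over a small fixed cube. These averages are precompact in $L^1_{\rm loc}$.

Pass to a convergent subsequence. The limit has vanishing second differences in all the directions $v$, so it is locally affine. Stepping over the hyperplanes again shows that it is a single affine function. Thus $h_i$ converges in $L^1_{\rm loc}(p_i(O'))$ to an affine function $\ell_i$.

\emph{Step 3.} The separating inequality passes to the limit, so each $\ell_i$ is constant by (c). By our normalization it is zero, and $\|h_i\|_{D_i}\to0$. For $y\in K_i$, \eqref{eq:convex} gives
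\[
h_i(y)\ge2h_i(y-sa)-h_i(y-2sa)-CQ(\psi)\qquad\text{when }p_i\psi=y-sa .
\]
Averaging over $\psi$ in small open subsets of $O'$ gives $\|h_i^-\|_{K_i}\to0$. This contradicts $\mathcal N=1$.
\end{proof}

\section{Anosov flows on covers of mixed manifolds}\label{s:proof}

We apply Lemma~\ref{lem:match} in two ways, with the same kind of domain. Given an integral vector $\psi_0\in V$ and an open convex cone $U$ containing it, choose a linear function $u$ with $u(\psi_0)=1$ and a narrow open convex cone $U_0$ around $\psi_0$. For large $A$ put
\[
\Pi=\{(\tau,\psi):\ \psi\in U_0,\ 1<u(\psi)<4A,\ A\,u(\psi)<\tau<2A\,u(\psi)\}.
\]
Let $O$ be the union of the images of $\Pi$ under the three maps $\psi$, $\tau\psi_0+\psi$ and $\tau\psi_0-\psi$. These convex sets overlap along the ray of $\psi_0$, and $\overline O\subset U$.

Suppose $V$ maps to the cohomology of a cusped manifold. Apply Theorem~\ref{thm:cusped} at a cusp $T$ with $a=\psi_0|_T$. On the cusps where $g=-a$, change the sign of the label. The law of $\tau g+\psi$ on $T$ is then the restriction of
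\begin{equation}\label{eq:law}
(1-2\theta)[\psi]+\theta[\tau\psi_0+\psi]+\theta[\tau\psi_0-\psi],
\end{equation}
and on the other cusps it is the restriction of $[\psi]$.

For $A$ large, these are the boundary values of a class in one of the closed cones $\overline K$. Adding a small multiple of a fixed rational class in $K$ gives a framed fibered class. Now average over lattice points of $\Pi$, against a continuous density that vanishes on the finitely many hyperplanes where $K$ changes. Let the small multiple tend to zero slowly as the lattice is refined. We conclude:
\begin{enumerate}
\item[$(*)$] Such averages of the laws \eqref{eq:law} are limits, in the sense of Section~\ref{s:match}, of laws of framed fibered classes with labels taken up to sign.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:framed}]
A \textbf{system} consists of a finite cover of each block with a rational class on it, subject to three conditions. The boundary values are nonzero, their laws agree across every torus, and on each component over a graph block the class is pulled back from the block. A generic class on $M$ gives a system. We show how to make the classes framed fibered over one more hyperbolic piece $N$, while keeping this property over the pieces where it already holds. Theorem~\ref{thm:glue} and Mayer--Vietoris then finish the proof.

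Let $V=\R\oplus H^1(M)$, where $(t,\xi)$ stands for $t$ times the given classes plus the pullback of $\xi$. Let $\psi_0=(1,0)$. Choose $U$ so narrow that boundary values stay nonzero and framed fibered classes stay in their cones. The indices are the pairs $i=(T,z)$, with $T\subset\partial N$ and $z$ a value occurring on $T$. Put $p_i(t,\xi)=tz+\xi|_T$, and choose coordinates on each target so that $p_i(\Z^d)=\Z^2$. Let $n$ run through the factorials.

We consider covers whose tori over $\partial N$ are assigned to the indices in the original proportions, and we record the law within each index. Let $\cE_n$ come from systems on the blocks other than $N$ that are framed fibered where required. Let $\cF_n$ come from framed fibered classes on covers of $N$, with labels taken up to sign. A common tuple supported near the sets $p_i(\overline O)$ gives the desired system, after we add negated copies. It remains to check (a)--(c).

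(a) The classes $\psi\in\overline O$ give the point masses. Given $i=(T,z)$ and $a$, use (P1) to choose $\xi\in H^1(M;\Q)$ with $\xi|_T=a$. Let $B$ be the graph block adjacent to $T$. Among its covers with value $z$ on $T$, add $s\xi$ on a small proportion, and $-s\xi$ on an equal proportion. This has the required effect at $T$.

It also spreads the law on each other torus $T'$ of $B$ by $\pm s\xi|_{T'}$. By (P3), the hyperbolic piece across $T'$ is not $N$. Take its components having a cusp with the relevant value, and on a suitable proportion of them add $sg$, where $g$ is given by Theorem~\ref{thm:cusped}(1) for $\xi|_{T'}$. This restores the matching at $T'$ and changes no other law. For small $s$ the framed fibered classes stay in their cones.

(b) Use $(*)$ at every cusp of every component of the given cover of $N$, each with two different values of $\theta$. Mixing these, we obtain the law \eqref{eq:law} on all cusps at once, with one common small $\theta$. We choose the two values far enough apart that $\theta$ can still be varied slightly, in either direction, on any single cusp. Average against a continuous density supported on $\overline\Pi$ that is positive exactly on $\Pi$ minus the hyperplanes. This gives (b), where $\rho$ is the average of \eqref{eq:law}.

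(c) By (a), the marginals of every continuous density supported in $O$ form a limit of $\cE_n$. Take a density on $\Pi$ concentrated near a generic point $(\tau,\psi)$. Use the same average of \eqref{eq:law} on both sides, and then vary $\theta$ in both directions at the index $i$ on the side $\cF_n$. The inequality in (c) forces $\ell_i(\tau p_i\psi_0)=\ell_i(p_i\psi)$. This holds on an open set of $(\tau,\psi)$, so $\ell_i$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem~\ref{thm:framed} we may assume that an integral class $\psi_0\in V=H^1(M)$ is framed fibered on each hyperbolic piece. After a further cover, the tangent bundles of these fibrations are trivial and (P1)--(P3) hold. Let $U$ be the cone of classes that restrict into the same fibered cones. The indices $i$ are now the cusps of the hyperbolic pieces, and $p_i$ is restriction. Let $\delta_i$ be the components of the classes $\delta$ of Proposition~\ref{prop:bundle}.

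Put $s=j!$ and $n=s^2$, for $j\to\infty$. Record a label $G$ over the torus $i$ as $(\pm G-\delta_i)/s$, with any choice of sign for each label. Let $\cE_n$ come from realizable labelled covers of the hyperbolic pieces, and $\cF_n$ from those of the graph blocks. We check the hypotheses of Lemma~\ref{lem:match}.

(a) Proposition~\ref{prop:bundle}, applied to the classes $s\psi$, gives the point masses. For the spreads, first add to $\psi$ a small multiple of a class $g$ from Theorem~\ref{thm:cusped}(1).

(b) Let $O'$ be $O$ minus the hyperplanes of Proposition~\ref{prop:graph}. After division by $s$, the laws $\nu_T$ and the shifts $\delta_i$ concentrate at zero. So for every continuous density supported on $\overline O$ that vanishes off $O'$, the marginals form a limit of $\cF_n$. Take for $\rho$ any such density that is positive on $O'$.

(c) Both sides have as limits the marginals of all continuous densities supported in $O'$. Hence $\sum_i\ell_i\circ p_i$ is constant. By $(*)$ and Proposition~\ref{prop:bundle}, we also get limits of $\cE_n$ by using the law \eqref{eq:law} at one index $i$ and $[\psi]$ at the others. Comparing with $[\psi]$ on the side $\cF_n$ gives
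\[
\ell_i(\tau p_i\psi_0)\ge\ell_i(p_i\psi)
\]
for generic $(\tau,\psi)\in\Pi$. The two sides have the same sum over $i$, so each inequality is an equality. Thus each $\ell_i$ is constant.

By Lemma~\ref{lem:match}, all blocks have realizable labelled covers whose laws agree up to sign. By Theorem~\ref{thm:glue}, a finite cover of $M$ carries a rotating pair. Proposition~\ref{prop:skew}, applied to a component of this cover, completes the proof.
\end{proof}

\begin{thebibliography}{BBMY}
\bibitem[Ag08]{Ag08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).
\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, EMS, 2015.
\bibitem[BC]{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).
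\bibitem[BFM]{BFM} T. Barthelm\'e, S. Frankel and K. Mann, \emph{Orbit equivalences of pseudo-Anosov flows on 3-manifolds}, Invent. Math. (2025).
\bibitem[BST]{BST} T. Barthelm\'e, F. Salmoiraghi and C. C. Tsang, \emph{There is only one transitive Anosov flow (in dimension 3, with orientable foliations, up to bicontact padding and Goodman surgeries)}, arXiv:2611.00977.
\bibitem[BBMY]{BBMY} F. B\'eguin, C. Bonatti, B. Ma and B. Yu, \emph{Construction of Anosov flows on fibered hyperbolic 3-manifolds}, arXiv:2603.06105.
\bibitem[BBY]{BBY} F. B\'eguin, C. Bonatti and B. Yu, \emph{Building Anosov flows on 3-manifolds}, Geom. Topol. 21 (2017).
\bibitem[Br]{Br} M. Brunella, \emph{Separating the basic sets of a nontransitive Anosov flow}, Bull. London Math. Soc. 25 (1993).
\bibitem[B+]{Buc} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini and M. B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. 6 (2014).
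\bibitem[CDW]{CDW} E. Chesebro, J. DeBlois and H. Wilton, \emph{Some virtually special hyperbolic 3-manifold groups}, Comment. Math. Helv. 87 (2012).
\bibitem[CF]{CF} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. 23 (2019).
\bibitem[DLW]{DLW} P. Derbez, Y. Liu and S. Wang, \emph{Chern--Simons theory, surface separability, and volumes of 3-manifolds}, J. Topol. 8 (2015).
\bibitem[Du]{Du} J. Duan, \emph{Universal $L^2$-torsion and sutured decomposition for 3-manifolds}, arXiv:2512.01305.
\bibitem[Fe]{Fe} S. Fenley, \emph{Quasigeodesic Anosov flows and homotopic properties of flow lines}, J. Differential Geom. 41 (1995).
\bibitem[FW]{FW} J. Franks and R. Williams, \emph{Anomalous Anosov flows}, Lecture Notes in Math. 819, Springer, 1980.
\bibitem[FK]{FK} S. Friedl and T. Kitayama, \emph{The virtual fibering theorem for 3-manifolds}, Enseign. Math. 60 (2014).
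\bibitem[FL]{FL} S. Friedl and W. L\"uck, \emph{Universal $L^2$-torsion, polytopes and applications to 3-manifolds}, Proc. London Math. Soc. 114 (2017).
\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem[Go]{Go} S. Goodman, \emph{Dehn surgery on Anosov flows}, Lecture Notes in Math. 1007, Springer, 1983.
\bibitem[GM]{GM} D. Groves and J. F. Manning, \emph{Quasiconvexity and Dehn filling}, Amer. J. Math. 143 (2021).
\bibitem[HW]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem[HT]{HT} M. Handel and W. Thurston, \emph{Anosov flows on new three manifolds}, Invent. Math. 59 (1980).
\bibitem[Ho]{Ho} S. Hozoori, \emph{Strongly adapted contact geometry of Anosov 3-flows}, J. Fixed Point Theory Appl. (2025).
\bibitem[Liu]{Liu} Y. Liu, \emph{A criterion for virtual Euler class one}, preprint, 2024.
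\bibitem[Ma]{Ma} T. Marty, \emph{Skewed Anosov flows are orbit equivalent to Reeb-Anosov flows in dimension 3}, arXiv:2301.00842.
\bibitem[Mi]{Mi} A. Minasyan, \emph{Virtual retraction properties in groups}, Int. Math. Res. Not. (2021).
\bibitem[MM]{MM} A. Minasyan and L. Mineh, \emph{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, Algebr. Geom. Topol. 25 (2025).
\bibitem[Pa]{Pa} N. Paulet, \emph{Anosov flows in dimension 3 from gluing building blocks with quasi-transverse boundary}, J. Mod. Dyn. (2025).
\bibitem[PS]{PS} T. Pinsky and F. Salmoiraghi, \emph{New Anosov flows via bicontact structures}, arXiv:2603.22250.
\bibitem[Po]{Po} R. Potrie, \emph{Anosov flows in dimension 3: an outside look}, arXiv:2410.06637.
\bibitem[PW]{PW} P. Przytycki and D. T. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Sc]{Sc} M. Scharlemann, \emph{Sutured manifolds and generalized Thurston norms}, J. Differential Geom. 29 (1989).
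\bibitem[Th]{Th} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986).
\bibitem[TW]{TW} W. Thurston and H. Winkelnkemper, \emph{On the existence of contact forms}, Proc. Amer. Math. Soc. 52 (1975).
\bibitem[Wi]{Wi} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton, 2021.
\end{thebibliography}

\end{document}
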